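\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[bookmarks]{hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{shadow}{Shadowing Lemma}
\newtheorem*{jump}{Lemma (Jump)}
\newtheorem*{steer}{Lemma (Steering)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\RT}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rel}{Rel}

\begin{document}

\title[Sinks or domination for reaction--diffusion systems]{Stable periodic solutions or domination for reaction--diffusion systems}
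\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dichotomy of Bonatti, D\'iaz and Pujals for time-periodic reaction--diffusion systems in any space dimension, perturbing only the local reaction term. For a $C^1$-generic reaction, every nontrivial homoclinic class has a dominated splitting of finite index or is a limit of stable periodic solutions. We also show that the lack of domination at the Morse index produces homoclinic tangencies. No spectral gap or inertial manifold is assumed. The proofs combine the observability of parabolic equations with an analysis of the solutions that decay very fast.
\end{abstract}

\maketitle

\section{Introduction}

In all that follows, $\Omega\subset\R^d$ is a bounded connected open set with smooth boundary, and $\D$ is a diagonal $m\times m$ matrix with positive entries $d_1,\dots,d_m$. The integers $d,m\geq1$ are arbitrary. We consider the system
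\begin{equation}\label{eq:main}
\partial_tu=\D\Delta u-u+f(t,x,u)\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega,\qquad u(t,x)\in\R^m.
\end{equation}
The \emph{reaction} $f$ belongs to the Banach space $\RT$ of $C^1$ maps $\R\times\overline\Omega\times\R^m\to\R^m$ that are $1$-periodic in $t$ and bounded together with their first derivatives, with the $C^1$ norm. The term $-u$ is a normalization that makes the system dissipative. On a bounded set of values of $u$, every $C^1$ reaction has this form.

The time-one map $\Phi_f$ of \eqref{eq:main} is an injective, compact, $C^1$ map of $X=C(\overline\Omega,\R^m)$. A periodic point is \emph{hyperbolic} if none of its Floquet multipliers has modulus one. Its \emph{Morse index} is the number of multipliers outside the unit circle, and it is a \emph{sink} if this number is zero. Sinks correspond to linearly stable periodic solutions. For a hyperbolic periodic point $p$, let $\Rel(p)$ consist of the orbit of $p$ and of the hyperbolic periodic orbits joined to it, in both directions, by transverse connecting orbits. The closure $H(p)$ of $\Rel(p)$ is the \emph{homoclinic class} of $p$. We call it \emph{nontrivial} when it is infinite.

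For diffeomorphisms, a homoclinic class with no weak form of hyperbolicity produces sinks or sources after a perturbation \cite{BDP}. Our aim is to obtain this dichotomy for \eqref{eq:main}, without leaving this class of equations.

\begin{thm}\label{thmA}
Let $f\in\RT$ and let $H(p)$ be a nontrivial homoclinic class of $\Phi_f$. At least one of the following holds.
\begin{enumerate}[label=$\mathrm{(\alph*)}$]
\item $H(p)$ has a dominated splitting, and the splitting $E\oplus F$ of least index expands volume along $F$ uniformly at the period.
\item There are $g_i\to f$ in $\RT$ and sinks of $\Phi_{g_i}$ whose orbits converge to $H(p)$ in the Hausdorff distance.
\end{enumerate}
If $H(p)$ has no dominated splitting, then for every $N>0$ the sinks in $\mathrm{(b)}$ can be chosen with all multipliers of modulus less than $e^{-Nn_i}$, where $n_i$ is the period.
\end{thm}

To define these terms, put $\HH=L^2(\Omega,\R^m)$. The derivative $D\Phi_f^n(y)$ extends to a compact operator $A^n(y)$ of $\HH$. A compact set $\Lambda=\Phi_f(\Lambda)$ has a \emph{dominated splitting of index $k\geq1$} if there is a norm-continuous family of rank $k$ projections of $\HH$, indexed by $y\in\Lambda$, whose ranges $F(y)$ and kernels $E(y)$ satisfy two conditions.
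\begin{description}
\item[Invariance] $A^1(y)F(y)=F(\Phi_f(y))$ and $A^1(y)E(y)\subset E(\Phi_f(y))$.
\item[Domination] for some $\ell\geq1$, we have $\|A^\ell(y)e\|\leq\frac12\|A^\ell(y)v\|$ for all $y\in\Lambda$ and all unit vectors $e\in E(y)$, $v\in F(y)$.
\end{description}
On $H(p)$, the splitting \emph{expands volume along $F$ uniformly at the period} if there is $c>0$ such that $|\det (A^n(q)|_{F(q)})|\geq e^{cn}$ for every $q\in\Rel(p)$ of period $n$.

Theorem~\ref{thmA} has the following consequences, proved in \S\ref{sec:cor}.

\begin{corollary}\label{cor:generic}
For $f$ in a residual subset of $\RT$, every nontrivial homoclinic class satisfies $\mathrm{(a)}$ or is a Hausdorff limit of orbits of sinks of $\Phi_f$ itself. In the second case \eqref{eq:main} has infinitely many stable periodic solutions.
\end{corollary}

\begin{corollary}\label{cor:bounded}
If the periods of the sinks of $\Phi_g$ are bounded uniformly for $g$ in a neighborhood of $f$, then every nontrivial homoclinic class of $\Phi_f$ satisfies $\mathrm{(a)}$.
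\end{corollary}

The same method produces tangencies. A homoclinic orbit of a hyperbolic periodic point is a \emph{homoclinic tangency} if the linearized equation along it has a nonzero solution that is bounded for $t\in\R$.

\begin{thm}\label{thmB}
Let $f\in\RT$, let $H(p)$ be a nontrivial homoclinic class, and let $r$ be the Morse index of $p$. If $H(p)$ has no dominated splitting of index $r$, then $f$ is a limit in $\RT$ of reactions for which the continuation of $p$ has a homoclinic tangency.
\end{thm}

These statements concern homoclinic classes and not the whole attractor, since we have no closing lemma for \eqref{eq:main}. We do not treat autonomous equations.

\subsection{A short account of the problem}

Newhouse \cite{Ne} found open sets of surface diffeomorphisms in which infinitely many sinks are generic. Ma\~n\'e \cite{Ma} proved that a $C^1$-generic surface diffeomorphism is hyperbolic or has infinitely many sinks or sources. Bonatti, D\'iaz and Pujals \cite{BDP} obtained the dichotomy in every finite dimension, with hyperbolicity replaced by domination. It was refined in \cite{ABC,BB}. The finite-dimensional counterparts of Theorem~\ref{thmB} are due to Pujals and Sambarino \cite{PS}, Wen \cite{Wen} and Gourmelon \cite{Go}.

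Which parts of the generic theory survive for parabolic equations, when only the nonlinearity may vary? This question is the theme of the survey of Joly and Raugel \cite{JR}. In space dimension at least two, the results closest to ours are generic transversality theorems. They are due to Brunovsk\'y and Pol\'a\v cik \cite{BP} for gradient equations, and to Brunovsk\'y, Joly and Raugel \cite{BJR} for general scalar equations. They treat one connecting orbit at a time, and give no information that is uniform over an invariant set. To our knowledge, neither Theorem~\ref{thmA} nor Theorem~\ref{thmB} was known for a class of local nonlinearities.

For order preserving equations, such as \eqref{eq:main} with $m=1$, domination of index one is automatic \cite{PT}, and the periods of stable solutions are bounded \cite{HP}. Corollary~\ref{cor:bounded} is a converse of sorts. On a homoclinic class, a robust bound on the stable periods forces domination of some finite index.

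\subsection{Why the previous approaches do not apply}

The arguments for diffeomorphisms rest on Franks' lemma \cite{Fra}, which realizes \emph{any} small change of the derivative along a finite orbit. One can then rotate a chosen plane and keep all the other directions fixed. The same freedom is used for cocycles of compact operators in \cite{BC}. For \eqref{eq:main}, the linearized equation is
\begin{equation}\label{eq:lin}
\partial_tw=\D\Delta w+B(t,x)w,\qquad\partial_\nu w=0,
\end{equation}
and a change of $f$ only adds a matrix $V(t,x)$ to $B$. This causes two difficulties.
\begin{itemize}
\item The perturbation $V$ is a multiplication operator. It acts on all the solutions at once, and it does nothing to a solution in a region where that solution is small.
\item Unit solutions of \eqref{eq:lin} do not form a compact family. They can oscillate or concentrate without bound, and then they decay arbitrarily fast. We cannot discard them by passing to a normally hyperbolic inertial manifold, because there may be none \cite{MSS}.
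\end{itemize}

\subsection{Outline of the proof of Theorem~\ref{thmA}}

A \emph{potential} is a bounded measurable matrix function $B(t,x)$. We write $U_B(t,s)$ for the evolution operator of \eqref{eq:lin} on $\HH$. The core of the paper is the following linear dichotomy.

\begin{thm}\label{thmC}
Given $r\geq1$, $L>0$ and $\eps\in(0,1]$, there are $C\geq1$ and $\lambda\in(0,1)$ with the following property. Let $B$ be a potential on $[0,n]\times\Omega$ with $\|B\|_\infty\leq L$. Let $F_0\subset\HH$ have dimension $r$, and let $E_n\subset\HH$ be closed of codimension $r$. Put
\[
F_j=U_B(j,0)F_0,\qquad E_j=U_B(n,j)^{-1}(E_n).
\]
Then at least one of the following holds.
\begin{enumerate}[label=$\mathrm{(\roman*)}$]
\item There are a potential $V$ with $\|V\|_\infty\leq\eps$ and a vector $v\in F_0\setminus\{0\}$ such that $U_{B+V}(n,0)v\in E_n$.
\item For all integers $1\leq j\leq j+\ell\leq n-2$ we have $\HH=E_j\oplus F_j$, the projection $P_j$ onto $F_j$ along $E_j$ has norm at most $C$, and all unit vectors $e\in E_j$, $v\in F_j$ satisfy
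\begin{equation}\label{eq:dom}
\|U_B(j+1,j)v\|\geq C^{-1},\qquad \|U_B(j+\ell,j)e\|\leq C\lambda^\ell\|U_B(j+\ell,j)v\|.
\end{equation}
\end{enumerate}
\end{thm}

Suppose that $H(p)$ has no dominated splitting of index $r$. By Theorem~\ref{thmC}, it contains an orbit segment along which any $r$-plane can be made to meet any subspace of codimension $r$. We insert this segment between two copies of a long orbit, and send a vector from the $r$ leading directions of the first copy into the approximate kernel of the second. This lowers the growth rate of $r$-dimensional volume. Repeating the operation for all the indices without domination, we obtain a contracting potential. The shadowing lemma and a version of Franks' lemma for reactions turn it into a sink.

\subsubsection{What is new and what is borrowed}
The following scheme goes back to Ma\~n\'e \cite{Ma}: two subspaces that no perturbation can bring together must form a uniform angle, and then must be dominated. For non-invertible maps, with the image and the kernel of the derivative as the two subspaces, it is carried out in \cite[\S4]{LPPR}. The estimate on exterior powers in \S\ref{sec:A} is of the type used in \cite{BV,BM}, and the averaging of exponents is in the spirit of \cite{BB}. Dividing an additive control by the state is a known device in bilinear control, see \cite{Kh}. Two points are specific to this paper.
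\begin{itemize}
\item We never try to realize a prescribed perturbation of the evolution operator. The argument is arranged so that only one solution has to be controlled at a time, and for one solution exact control by a small potential is possible.
\item A solution that decays very fast behaves like a vector in a kernel, since a small potential can send it exactly into any given subspace of codimension $r$. This supplies the missing compactness.
\end{itemize}

\subsection{Plan of the paper}
In \S\ref{sec:prelim} we collect the linear estimates, relate Theorem~\ref{thmC} to dominated splittings, and prove Franks' lemma for reactions. In \S\ref{sec:AB} we deduce Theorems~\ref{thmA} and~\ref{thmB} and the corollaries from Theorem~\ref{thmC}. Theorem~\ref{thmC} is proved in \S\ref{sec:C}, using only \S\ref{sec:lin}.

\section{Weak hyperbolicity for parabolic systems}\label{sec:prelim}

\subsection{Linear estimates}\label{sec:lin}

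We write $\|\cdot\|$ for the norm of $\HH$ and of operators on $\HH$. In each argument, all the potentials are bounded by a common constant. The constants $c,C>0$ may depend on that bound, on $\Omega$ and $\D$, and on the parameters indicated, but not on the potential itself. An \emph{adjoint solution} is a function $\xi(t)=U_B(T,t)^*\xi(T)$. After reversing time it solves an equation of the form \eqref{eq:lin}, so the facts below apply to it as well. For the standard parabolic estimates we refer to \cite{He81,LSU}.

\smallskip\noindent\textbf{(P1) Smoothing.} For $0\leq t-s\leq3$, the operator $U_B(t,s)$ has norm at most $C$ on $L^1$, $L^2$ and $L^\infty$. For $\tau>0$, a solution $w$ has H\"older norm at most $C_\tau\|w(s)\|_{L^1}$ on $[s+\tau,s+3]\times\overline\Omega$.

In particular, the operators $U_B(s+1,s)$ and their adjoints send the unit ball of $\HH$ into a fixed compact convex symmetric set $\mathcal K$. Hence their singular values satisfy $\sigma_j\leq s_j$, for a fixed sequence $s_j\to0$.

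\smallskip\noindent\textbf{(P2) Dependence on the potential.} For $1\leq t-s\leq3$,
\[
\|U_{B+V}(t,s)-U_B(t,s)\|_{L^1\to L^2}\leq C\|V\|_\infty.
\]
Moreover, on bounded sets of potentials, the map $B\mapsto U_B(n,0)$ is uniformly continuous from the $L^1$ distance to the operator norm.

Both facts follow from (P1) and the formula
\[
U_{B+V}(t,s)-U_B(t,s)=\int_s^tU_{B+V}(t,\sigma)V(\sigma)U_B(\sigma,s)\,d\sigma .
\]
For the first, one of the two evolution operators acts for a time at least $1/2$. For the second, $\|V(\sigma)U_B(\sigma,s)\|$ is bounded, and it is at most $C_\tau\|V(\sigma)\|_{L^2}$ when $s+\tau\leq\sigma\leq s+1$.

\smallskip\noindent\textbf{(P3) Backward uniqueness} \cite{BT}\textbf{.} The operators $U_B(t,s)$ are injective. If $S$ is spanned by finitely many eigenfunctions of $\D\Delta$ and $w(0)\in S$, then $\|w(t)\|\geq c_S\|w(0)\|$ for $0\leq t\leq3$.

Indeed, the quotient $Q=\langle-\D\Delta w,w\rangle/\|w\|^2$ satisfies $Q'\leq\|B\|_\infty^2/2$, and $(\log\|w\|)'\geq-Q-\|B\|_\infty$.

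\smallskip\noindent\textbf{(P4) Observability.} A \emph{cylinder} is a set $Z=J\times\omega$, where $J\subset(0,1)$ is an open interval and $\omega\subset\Omega$ is an open ball. Every solution $w$ and every adjoint solution $\xi$ on $[0,1]$ satisfy
\begin{equation}\label{eq:obs}
\|w(1)\|\leq C_Z\int_Z|w|,\qquad \|\xi(0)\|\leq C_Z\int_Z|\xi|.
\end{equation}

This is a classical consequence of the Carleman estimate of Fursikov and Imanuvilov \cite{FI}, see \cite{FGGP} for the Neumann condition. That estimate reads as follows. Given a ball $\omega'\subset\Omega$ and $T>0$, put $\vartheta=1/(t(T-t))$. There are a positive function $a\in C^2(\overline\Omega)$ and constants $C,s_0$ such that, for $s\geq s_0$ and every scalar function $\varphi$ with $\partial_\nu\varphi=0$,
\[
\int_0^T\!\!\!\int_\Omega(s\vartheta)^3e^{-2s\vartheta a}\varphi^2\leq
C\int_0^T\!\!\!\int_\Omega e^{-2s\vartheta a}|\partial_t\varphi-d_i\Delta\varphi|^2
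+C\int_0^T\!\!\!\int_{\omega'}(s\vartheta)^3e^{-2s\vartheta a}\varphi^2 .
\]
The same function $a$ serves for all $i$, since a change of $d_i$ is a rescaling of time. We sum over the components of $w$ and take $s$ large to absorb $Bw$. Together with (P1), this gives $\|w(1)\|\leq C\|w\|_{L^2(Z')}$ for a cylinder $Z'\Subset Z$. The interior estimate $\|w\|_{L^2(Z')}\leq C\|w\|_{L^1(Z)}$ then gives \eqref{eq:obs}.

\subsection{Hyperbolic orbits and shadowing}\label{sec:shadow}

By the maximum principle and the Schauder estimates, the bounded entire solutions of \eqref{eq:main} satisfy $|u|\leq\sqrt m\,\|f\|_\infty$, and $|\partial_tu|+|\nabla u|$ is bounded in terms of $\|f\|_{C^1}$. In particular homoclinic classes are compact.

For $y\in X$, let $u_y$ be the solution on $[0,1]$ that starts at $y$, and put
\[
B_y(t,x)=\partial_uf(t,x,u_y(t,x))-I.
\]
Then $A^1(y)=U_{B_y}(1,0)$, and $B_y$ depends continuously on $(f,y)$ in the sup norm. The \emph{potential of a sequence} $(y_j)$ is the potential equal to $B_{y_j}(t-j,x)$ for $j<t<j+1$.

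A bounded orbit $(z_j)_{j\in\Z}$ is \emph{hyperbolic} if the sequence $A^1(z_j)$ has an exponential dichotomy. By (P1), it does not matter whether we work in $X$ or in $\HH$. A connecting orbit between hyperbolic periodic orbits of the same Morse index is transverse exactly when it is hyperbolic. Hyperbolic periodic and homoclinic orbits persist under small perturbations of $f$, and move by a uniformly small amount. For these facts, and for the next lemma, see \cite{He94,SW}.

\begin{shadow}
Let $K$ be a finite union of hyperbolic periodic orbits of the same Morse index and of transverse orbits connecting them. For every small $\delta>0$ there is $\delta'>0$ such that every $\delta'$-pseudo-orbit $(y_j)_{j\in\Z}$ in $K$ is $\delta$-shadowed by a unique orbit, and this orbit is hyperbolic.
\end{shadow}

By uniqueness, the shadowing orbit is periodic when $(y_j)$ is. It is asymptotic to a periodic orbit of $K$ when $(y_j)$ eventually follows that orbit.

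Take finitely many orbits in $\Rel(p)$, including that of $p$, and add transverse orbits connecting each of them to $p$ in both directions. We call the resulting set $K$ a \emph{skeleton} of $H(p)$. The Shadowing Lemma shows that $K\subset H(p)$. Once $\delta'$ is fixed, a \emph{loop} of length $n$ is a $\delta'$-pseudo-orbit $y_0,\dots,y_n$ in $K$ with $y_0=y_n=p$. Its potential is defined on $[0,n]$. Loops can be concatenated, and every finite orbit segment of $K$ is part of a loop.

\subsection{A criterion for domination}

\begin{definition}
A potential $B$ on $[0,n]$ is \emph{$(r,\eps)$-mixing} if alternative (i) of Theorem~\ref{thmC} holds for every choice of $F_0$ and $E_n$.
\end{definition}

If the restriction of $B$ to an interval with integer ends is $(r,\eps)$-mixing, then so is $B$. To see this, push $F_0$ forward and pull $E_n$ back. Also, a potential within $\eps'$ of an $(r,\eps)$-mixing one is $(r,\eps+\eps')$-mixing.

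\begin{prop}\label{prop:mix}
Assume Theorem~\ref{thmC}. If $H(p)$ has no dominated splitting of index $r$, then for every $\eps\in(0,1]$ some orbit segment in $\Rel(p)$ has an $(r,\eps)$-mixing potential.
\end{prop}

\begin{proof}
Suppose not. Since $\Rel(p)$ is dense in $H(p)$, no orbit segment in $H(p)$ is $(r,\eps/2)$-mixing. Every segment therefore carries projections $P_j$ as in alternative (ii), with uniform constants. Writing $A_j=U_B(j+1,j)$, they satisfy $P_{j+1}A_j=A_jP_j$.

\emph{Compactness.} Let $2\leq j\leq n-3$. A vector of $F_j$ of norm at most $C$ has the form $A_{j-1}v$ with $\|v\|\leq C^2$. So $P_j$ sends the unit ball into $C^2\mathcal K$. The same holds for $P_j^*$, because $P_j=(A_j|_{F_j})^{-1}P_{j+1}A_j$. If $\Pi_i$ are orthogonal projections of finite rank increasing to the identity, it follows that $\|P_j-\Pi_iP_j\Pi_i\|\to0$ uniformly. Hence all these $P_j$ lie in one norm-compact set $\mathcal P$ of rank $r$ projections.

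Let $y\in H(p)$, and consider the segments from $\Phi_f^{-n}(y)$ to $\Phi_f^n(y)$. A diagonal argument gives a sequence $(P_j)_{j\in\Z}$ in $\mathcal P$ along the orbit of $y$. It satisfies $P_{j+1}A_j=A_jP_j$, $\|P_j\|\leq C$ and \eqref{eq:dom}.

\emph{Uniqueness.} Let $(P_j')$ be another such sequence, with kernels $E'_j$ and ranges $F'_j$. By \eqref{eq:dom}, if $e\in E_0$ and $x\notin E_0$, then $\|A^\ell(y)e\|/\|A^\ell(y)x\|\to0$. The same holds for $E_0'$. If $E_0\neq E_0'$, then by equality of the codimensions there are $e\in E_0\setminus E_0'$ and $e'\in E'_0\setminus E_0$. Each would grow faster than the other, which is absurd. So $E_0=E_0'$, and likewise $E_j=E_j'$ for all $j$.

Now let $v\in F_0'$, and let $v'\in F'_{-\ell}$ be its preimage. We have
\[
\|P_{-\ell}v'\|\geq\dist(v',E_{-\ell})\geq\|v'\|/C,\qquad \|v'-P_{-\ell}v'\|\leq 2C\|v'\|.
\]
By \eqref{eq:dom}, $\|v-P_0v\|\leq2C^3\lambda^\ell\|P_0v\|$. Letting $\ell\to\infty$ gives $v\in F_0$. Thus $P_0=P_0'$.

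Uniqueness and the compactness of $\mathcal P$ show that $y\mapsto P_0$ is invariant and continuous. It is a dominated splitting of index $r$, a contradiction.
\end{proof}

\subsection{Franks' lemma for reactions}

We call $f\in\RT$ \emph{regular} if all the bounded entire solutions of \eqref{eq:main} are real analytic in $x\in\Omega$. Regular reactions are dense. Indeed, on a large ball of values of $u$, we can approximate $f$ by a polynomial in $x$, $u$, $\cos2\pi t$ and $\sin2\pi t$. The ball contains the values of all bounded entire solutions, and solutions of parabolic systems with analytic data are analytic in the space variables \cite{Fri}.

\begin{lemma}\label{lem:franks}
Let $f$ be regular. Let $\Gamma=\Phi_f(\Gamma)$ be a countable compact set, and let $z_0,\dots,z_{n-1}$ be an orbit segment made of distinct isolated points of $\Gamma$. There are linear maps $V\mapsto G_iV\in\RT$ and $V\mapsto S_iV$, defined for potentials $V$ on $[0,n]$ and for $i\geq1$, with the following properties.
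\begin{enumerate}[label=$\mathrm{(\arabic*)}$]
\item $\|G_iV\|_{C^1}\leq C_0\|V\|_\infty$, where $C_0$ depends only on a bound for $\|f\|_{C^1}$.
\item The solutions $u_y$, $y\in\Gamma$, are also solutions for $f+G_iV$. The potential of the segment changes by $S_iV$, and the potentials of the other points of $\Gamma$ do not change.
\item $\|S_iV\|_\infty\leq\|V\|_\infty$, and $S_iV\to V$ in $L^1$ as $i\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u_j=u_{z_j}$, and define on $(0,1)\times\Omega$
\[
\rho_j(t,x)=\min\bigl(\{1\}\cup\{|u_y(t,x)-u_j(t,x)|:y\in\Gamma,\ y\neq z_j\}\bigr).
\]
This function is continuous, since $\Gamma\setminus\{z_j\}$ is compact. For $y\neq z_j$, the function $u_y(t,\cdot)-u_j(t,\cdot)$ is analytic, and it is not identically zero by backward uniqueness. So its zero set has measure zero. As $\Gamma$ is countable, the open set $\{\rho_j>0\}$ has full measure.

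Choose smooth functions $0\leq\chi_{j,i}\leq1$, compactly supported in $\{\rho_j>0\}$, that tend to $1$ almost everywhere as $i\to\infty$. Let $V_{j,i}$ be the product of $\chi_{j,i}$ with the mollification of $V(j+\cdot,\cdot)$ at scale $1/i$. Define $S_iV(j+t,x)=V_{j,i}(t,x)$. Then (3) holds, and $\|V_{j,i}\|_{C^1}\leq C_i\|V\|_\infty$ for some $C_i\geq1$.

Fix a smooth function $\beta$ on $\R^m$, supported in the unit ball and equal to $1$ near $0$. Take $0<\tau_i\leq1/C_i$ such that $\rho_j>2\tau_i$ on the support of $\chi_{j,i}$, for every $j$. For $0\leq t\leq1$ put
\[
G_iV(t,x,u)=\sum_{j=0}^{n-1}\beta\Bigl(\frac{u-u_j(t,x)}{\tau_i}\Bigr)\,V_{j,i}(t,x)\,\bigl(u-u_j(t,x)\bigr),
\]
and extend periodically in $t$. The terms have disjoint supports. The $j$th term vanishes near the graph of $u_y$ for $y\neq z_j$. On the graph of $u_j$ it vanishes and has $u$-derivative $V_{j,i}$. This proves (2).

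The $j$th term and its first derivatives are bounded by a constant times
\[
\|V\|_\infty\bigl(1+\|\partial_tu_j\|_\infty+\|\nabla u_j\|_\infty\bigr)+\tau_i\|V_{j,i}\|_{C^1}.
\]
This proves (1).
\end{proof}

\section{Proofs of Theorems~\ref{thmA} and~\ref{thmB}}\label{sec:AB}

In this section we assume Theorem~\ref{thmC}. We write $H=H(p)$, and $\mathcal O$ for the orbit of $p$. Fix $\eps\in(0,1]$, and fix $\delta>0$ so small that some point of $H$ is at distance more than $4\delta$ from $\mathcal O$. Whenever a skeleton is chosen, we take $\delta'$ small enough that pseudo-orbits are $\delta$-shadowed and that the potentials of a pseudo-orbit and of its shadow differ by at most $\eps$.

\subsection{Proof of Theorem~\ref{thmA}}\label{sec:A}

Assume that (a) fails. We will find $g$ within $C\eps$ of $f$, with a sink whose orbit is within $3\delta$ of $H$. Here $C$ does not depend on $\eps$ or $\delta$.

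\smallskip\noindent\textbf{Step 1. A bound for $k$-dimensional volume.} We choose $k\geq1$, $\theta\in\R$ and $q\in\Rel(p)$ such that $H$ has no dominated splitting of index less than $k$, and
\begin{equation}\label{eq:vol}
\lim_{n\to\infty}\tfrac1n\log\|\wedge^kA^n(q)\|\leq k\theta .
\end{equation}

If $H$ has a dominated splitting, let $k$ be the least index, and put $\theta=\eps$ and $N=0$. By domination, the $k$ largest multipliers of a periodic point are those along $F$. Since (a) fails, some $q$ satisfies \eqref{eq:vol}.

If $H$ has no dominated splitting, let $N>0$ be given, and put $\theta=-N$ and $q=p$. By (P1), \eqref{eq:vol} holds as soon as $s_1\cdots s_k\leq e^{k\theta}$, which is true for $k$ large.

By Proposition~\ref{prop:mix}, for each $r<k$ there is an $(r,\eps)$-mixing segment in $\Rel(p)$. Choose a skeleton that contains these segments, the point $q$, and a finite set that is $\delta$-dense in $H$. Then there is an $(r,\eps)$-mixing loop for each $r<k$.

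\smallskip\noindent\textbf{Step 2. Averaging the exponents.} Let $\mathcal A$ be the set of $b\in\R^k$ with the following property. For every $\gamma>0$ there is a loop of arbitrarily large length $n$, with potential $B$, and there is $V$ with $\|V\|_\infty\leq\eps$, such that
\begin{equation}\label{eq:A}
\|\wedge^jU_{B+V}(n,0)\|\leq e^{n(b_j+\gamma)}\qquad(1\leq j\leq k).
\end{equation}
The set $\mathcal A$ is closed, and it is stable under increasing coordinates. Loops that turn many times around $q$ show that it contains a vector with $b_k=k\theta$. We put $b_0=0$.

\begin{lemma}\label{lem:avg}
If $b\in\mathcal A$ and $1\leq r<k$, then the vector obtained by replacing $b_r$ with $(b_{r-1}+b_{r+1})/2$ belongs to $\mathcal A$.
\end{lemma}

\begin{proof}
Let $M=U_{B+V}(n,0)$ satisfy \eqref{eq:A}. Take a singular value decomposition $Me_i=\sigma_iv_i$, with $\sigma_1\geq\sigma_2\geq\cdots$. Put
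\[
F=\operatorname{span}(v_1,\dots,v_r),\qquad E=\operatorname{span}(e_1,\dots,e_r)^\perp.
\]
Along the $(r,\eps)$-mixing loop there is an $\eps$-perturbation whose evolution operator $W$ sends a nonzero vector of $F$ into $E$. Equivalently,
\begin{equation}\label{eq:zero}
\langle e_1\wedge\dots\wedge e_r,\ Wv_1\wedge\dots\wedge Wv_r\rangle=0 .
\end{equation}
The length $\ell$ of this loop and the bound on $\|W\|$ do not depend on $M$.

Write $\wedge^rM=R+R'$, where $R$ is the rank one part given by the largest singular value. Then $\|R\|=\sigma_1\cdots\sigma_r$ and $\|R'\|=\sigma_1\cdots\sigma_{r-1}\sigma_{r+1}$. By \eqref{eq:zero}, $R(\wedge^rW)R=0$. Therefore
\[
\|\wedge^r(MWM)\|\leq3\|W\|^r\|R\|\,\|R'\|=3\|W\|^r\,\|\wedge^{r-1}M\|\,\|\wedge^{r+1}M\|.
\]
For $j\neq r$ we use $\|\wedge^j(MWM)\|\leq\|W\|^j\|\wedge^jM\|^2$. The operator $MWM$ comes from an $\eps$-perturbation along a loop of length $2n+\ell$, because the three perturbations act on disjoint time intervals. Taking $n$ large proves the lemma.
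\end{proof}

For $T\geq0$ put $b_j(T)=j\theta+Tj(k-j)$. Then $b(T)\in\mathcal A$ for some $T>0$. Suppose $k\geq2$. The average of $b_{r-1}(T)$ and $b_{r+1}(T)$ equals $b_r(T)-T$. Applying Lemma~\ref{lem:avg} for $r=1,\dots,k-1$ in turn, we lower each of these coordinates by at least $T$. Since $j(k-j)\leq k^2/4$, we get $b((1-4/k^2)T)\in\mathcal A$. By iteration and closedness, $b(0)\in\mathcal A$. For $k=1$ this holds trivially.

So there are a loop and an $\eps$-perturbation with $\|U_{B+V}(n,0)\|\leq e^{n(\theta+\eps)}$. Replacing $V$ with $V-3\eps I$, we obtain
\begin{equation}\label{eq:contr}
\|V\|_\infty\leq4\eps,\qquad\|U_{B+V}(n,0)\|<e^{-Nn}.
\end{equation}

\smallskip\noindent\textbf{Step 3. From a loop to a periodic orbit.} Call a loop \emph{good} if it admits $V$ as in \eqref{eq:contr}. A sufficiently high power of a good loop, followed by any fixed loop, is again good. Hence there is a good loop $Y$ that is $\delta$-dense in $H$. It contains a point at distance more than $3\delta$ from $\mathcal O$.

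Let $Y_0$ be a loop that follows $\mathcal O$ for more than twice the length of $Y$. Let $Y'$ be a high power of $Y$ followed by $Y_0$. Then $Y'$ is good. Denote its length by $n$, and its perturbed potential by $\widehat B$, so that $\|U_{\widehat B}(n,0)\|<e^{-Nn}$.

The periodic repetition of $Y'$ is shadowed by a hyperbolic orbit with $z_{j+n}=z_j$. This orbit is within $\delta+\delta$ of $H$ in the Hausdorff distance, and its potential is within $5\eps$ of $\widehat B$.

The least period of this orbit is $n$. To see this, consider the times $j\in\Z/n\Z$ at which $\dist(z_j,\mathcal O)>2\delta$. There is such a time in every copy of $Y$, and there is none in $Y_0$. So this set of times has a unique longest gap, and no nontrivial translation preserves it.

\smallskip\noindent\textbf{Step 4. Changing the reaction.} Take a regular $f'$ within $\eps$ of $f$. Choose it so close to $f$ that the continuation $z'$ of $z$ has least period $n$, is within $3\delta$ of $H$, and has a potential $B'$ within $6\eps$ of $\widehat B$. Apply Lemma~\ref{lem:franks} to the orbit $z'$ and to $V'=\widehat B-B'$.

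The reaction $g=f'+G_iV'$ is within $(1+6C_0)\eps$ of $f$. It has $z'$ as a periodic orbit, with monodromy operator $U_{B'+S_iV'}(n,0)$. By (P2), this operator tends to $U_{\widehat B}(n,0)$ in norm as $i\to\infty$. For $i$ large, all the multipliers of $z'$ have modulus less than $e^{-Nn}\leq1$. This proves (b) and the last assertion of the theorem. \qed

\subsection{Proof of the corollaries}\label{sec:cor}

Since $H$ is infinite, the periods of orbits that converge to $H$ in the Hausdorff distance tend to infinity. This gives Corollary~\ref{cor:bounded}.

For Corollary~\ref{cor:generic}, let $(\mathcal U_i)$ be a countable basis of the space of nonempty compact subsets of $X$. Let $\mathcal G_i\subset\RT$ be the set of reactions that have a sink with orbit in $\mathcal U_i$. It is open. The set
\[
\mathcal R=\bigcap_i\bigl(\mathcal G_i\cup(\RT\setminus\overline{\mathcal G_i})\bigr)
\]
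is therefore residual. Let $f\in\mathcal R$, and let $H$ be a nontrivial class that does not satisfy (a). Whenever $H\in\mathcal U_i$, Theorem~\ref{thmA} gives $f\in\overline{\mathcal G_i}$, and hence $f\in\mathcal G_i$. So $H$ is a limit of orbits of sinks of $\Phi_f$. \qed

\subsection{Proof of Theorem~\ref{thmB}}

Here we also use the Jump Lemma of \S\ref{sec:jump}. A sink has a trivial class, so $r\geq1$. By Proposition~\ref{prop:mix}, some skeleton has an $(r,\eps)$-mixing loop that contains a point at distance more than $3\delta$ from $\mathcal O$. Extend this loop by $\mathcal O$ in both directions and shadow it. We get a transverse homoclinic orbit of $p$.

Pass to a regular $f'$ within $\eps$ of $f$, and close enough to it. We obtain the continuation $\mathcal O'$ of $\mathcal O$ and a transverse homoclinic orbit $(z_j)$ of $\mathcal O'$, whose potential $B$ is $(r,3\eps)$-mixing on an interval $[0,n]$. The points $z_j$ are distinct, and they are isolated in the countable compact set $\Gamma=\mathcal O'\cup\{z_j\}$.

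Put $A_j=U_B(j+1,j)$. Let $F_j$ and $E_j$ be the unstable and stable spaces of the exponential dichotomy, and let $P_j$ be the projection onto $F_j$ along $E_j$. It has rank $r$. By the mixing property, there are $v\in F_0\setminus\{0\}$ and $V$ with $\|V\|_\infty\leq3\eps$ such that
\[
e:=U_{B+V}(n,0)v\in E_n.
\]
By (P3), $A_ne\neq0$. Apply the Jump Lemma on $[n,n+1]$ to the vector $e$. It extends $V$ to potentials $V_a$ on $[0,n+1]$, of norm at most $3\eps$, such that
\[
U_{B+V_a}(n+1,0)v=A_n(e+a).
\]
These potentials depend continuously on $a$ in a small closed ball $\mathbb D\subset F_n$ centered at $0$.

Apply Lemma~\ref{lem:franks} to $\Gamma$ and the segment $z_0,\dots,z_n$. Consider the continuous maps
\[
\psi_i:\mathbb D\to F_n,\qquad\psi_i(a)=(A_n|_{F_n})^{-1}P_{n+1}\,U_{B+S_iV_a}(n+1,0)v .
\]
The family $(V_a)$ is compact in $L^\infty$, so $S_iV_a\to V_a$ in $L^1$ uniformly in $a$. By (P2), $\psi_i$ tends uniformly to the identity. For $i$ large, Brouwer's theorem gives $a\in\mathbb D$ with $\psi_i(a)=0$.

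Put $g=f'+G_iV_a$, which is within $(1+3C_0)\eps$ of $f$. For $g$, the orbit $\mathcal O'$ is still hyperbolic and $(z_j)$ is still homoclinic to it. The potential of $(z_j)$ has changed only on $[0,n+1]$. The linearized solution with value $v$ at time $0$ starts in $F_0$ and arrives in $E_{n+1}$, so it extends to a nonzero solution bounded on $\R$. Thus $(z_j)$ is a homoclinic tangency. \qed

\section{Proof of Theorem~\ref{thmC}}\label{sec:C}

We first control a solution that does not decay too fast, and then one that does. The uniform angle and the domination follow from these two statements.

\subsection{Solutions that decay slowly}\label{sec:jump}

\begin{lemma}\label{lem:cyl}
For every $\kappa>0$ there are $c>0$ and a finite family of cylinders with the following property. If a solution satisfies $\|w(1)\|\geq\kappa\|w(0)\|$, then $|w|\geq c\|w(0)\|$ on one of these cylinders. The same holds for adjoint solutions, with the times $0$ and $1$ exchanged.
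\end{lemma}

\begin{proof}
Normalize $\|w(0)\|=1$. By (P1), $\|w(1/2)\|\geq\kappa/C$, so $|w(1/2,x_0)|\geq2c$ at some $x_0\in\overline\Omega$. By the H\"older bound, $|w|\geq c$ for $|t-1/2|<\rho$ and $|x-x_0|<\rho$, where $\rho\in(0,1/4)$ depends only on $\kappa$. By compactness of $\overline\Omega$, there are finitely many balls in $\Omega$ such that every set $\{x\in\Omega:|x-x_0|<\rho\}$ contains one of them.
\end{proof}

\begin{jump}
For all $\kappa,\eps>0$ there is $\eta\in(0,1]$ with the following property. Suppose that $v\neq0$, $\|U_B(1,0)v\|\geq\kappa\|v\|$ and $\|a\|\leq\eta\|v\|$. Then there is a potential $V$ on $[0,1]$ with $\|V\|_\infty\leq\eps$ and
\[
U_{B+V}(1,0)v=U_B(1,0)(v+a).
\]
For fixed $B$ and $v$, and for $a$ in a small enough ball of a given finite-dimensional subspace, $V$ can be chosen continuously in $a$ for the sup norm.
\end{jump}

\begin{proof}
Normalize $\|v\|=1$ and put $w(t)=U_B(t,0)v$. Let $Z$ be a cylinder from Lemma~\ref{lem:cyl} on which $|w|\geq c$.

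By \eqref{eq:obs}, the map $\xi|_Z\mapsto\langle\xi(0),a\rangle$ is a well defined linear form on the restrictions to $Z$ of adjoint solutions. Its norm for $L^1(Z)$ is at most $C\|a\|$. By the Hahn--Banach theorem, it is represented by a function $h$, supported in $Z$, with $\|h\|_\infty\leq C\|a\|$. This means that
\[
\int_0^1U_B(1,t)h(t)\,dt=U_B(1,0)a .
\]
Put $y(t)=w(t)+\int_0^tU_B(t,s)h(s)\,ds$. Then
\[
\partial_ty=\D\Delta y+By+h,\qquad y(0)=v,\qquad y(1)=U_B(1,0)(v+a).
\]
By (P1), $\|y-w\|_\infty\leq C\|a\|$. If $\eta$ is small, then $|y|\geq c/2$ on $Z$.

Define $V=hy^{\mathsf T}/|y|^2$ on $Z$, and $V=0$ elsewhere. Then $Vy=h$, so $y$ solves the equation with potential $B+V$. Also $\|V\|_\infty\leq2C\eta/c\leq\eps$ for $\eta$ small.

For the last assertion, choose $h$ on a basis of the subspace and extend it linearly in $a$.
\end{proof}

\subsection{Solutions that decay fast}

The next lemma makes no assumption on the shape of $w$, which may oscillate or concentrate at any scale.

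\begin{steer}
For all $r\geq1$ and $\eps\in(0,1]$ there is $\kappa>0$ with the following property. Let $B$ be a potential on $[0,3]$, and let $w$ be a solution with $\|w(2)\|<\kappa\|w(1)\|$. Let $E\subset\HH$ be a closed subspace of codimension at most $r$. Then there is $V$ with $\|V\|_\infty\leq\eps$ and $U_{B+V}(3,0)w(0)\in E$.
\end{steer}

\begin{proof}
Normalize $\|w(1)\|=1$. Consider the convex symmetric set of sources
\[
\mathcal C=\{h\in L^1((0,1)\times\Omega,\R^m):\ |h|\leq|w|\text{ a.e.},\ \|h\|_{L^1}\leq1\},
\]
and put $\mathcal Th=\int_0^1U_B(3,t)h(t)\,dt$.

\emph{A source aimed at $E$.} Let $S$ be the span of orthonormal eigenfunctions $\phi_0,\dots,\phi_r$ of $\D\Delta$, and let $\Pi$ be the orthogonal projection onto $S$. Let $\xi$ be an adjoint solution on $[0,3]$ such that $\xi(3)$ is a unit vector of $S$. By (P3) and (P1), $\|\xi(0)\|\geq c$ and $\|\xi(1)\|\leq C$. By Lemma~\ref{lem:cyl}, $|\xi|\geq c$ on a cylinder $Z$ from a fixed finite family.

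By \eqref{eq:obs}, $\int_Z|w|\geq c_0$ for a uniform constant $c_0\in(0,1]$. Let $h$ be the multiple of $\mathbf 1_Z\,|w|\,\xi/|\xi|$ by the positive number that makes $\|h\|_{L^1}=c_0$. Then $h\in\mathcal C$, and
\[
\langle\mathcal Th,\xi(3)\rangle=\int_Zh\cdot\xi\geq cc_0=:2c_1 .
\]
So the support function of the convex set $\Pi\mathcal T\mathcal C\subset S$ is at least $2c_1$ on the unit sphere. Hence this set contains the open ball of radius $2c_1$. Choose $h_0,\dots,h_r\in\mathcal C$ with $\Pi\mathcal Th_i=c_1\phi_i$.

The $r+1$ vectors $\mathcal Th_i$ are linearly dependent modulo $E$. So there is a combination $h=\sum\alpha_ih_i$ with $\sum|\alpha_i|=1$ and $\mathcal Th\in E$. It satisfies $h\in\mathcal C$ and $\|\mathcal Th\|\geq c_2:=c_1/\sqrt{r+1}$. Put $y=\int_0^1U_B(2,t)h(t)\,dt$. By (P1),
\begin{equation}\label{eq:y}
c\leq\|y\|\leq C,\qquad U_B(3,2)y=\mathcal Th\in E,\qquad\|U_B(3,2)y\|\geq c_2 .
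\end{equation}

\emph{Realizing the source.} Define $W=hw^{\mathsf T}/|w|^2$ at the points where $0<t<1$ and $w\neq0$, and $W=0$ elsewhere. Then $\|W\|_\infty\leq1$ and $Ww=h$. For $0<s\leq\eps$ put $v=U_{B+sW}(2,0)w(0)$. Duhamel's formula gives
\[
v=w(2)+s\int_0^1U_{B+sW}(2,t)h(t)\,dt .
\]
Take $\kappa=s^2$. By (P2) and the bound $\|h\|_{L^1}\leq1$, we get
\[
\|v-sy\|\leq Cs^2.
\]
By \eqref{eq:y}, for all sufficiently small $s$ we have $\|v\|\geq cs$ and $\|U_B(3,2)v\|\geq\kappa_1\|v\|$. The constants $c$ and $\kappa_1$ do not depend on $s$, $w$, $B$ or $E$.

Let $\eta$ be given by the Jump Lemma for $\kappa_1$ and $\eps$. Fix $s$ so small that $Cs^2\leq\eta cs$. This fixes $\kappa$. The Jump Lemma on $[2,3]$, with $a=sy-v$, gives a potential $V'$ of norm at most $\eps$ such that
\[
U_{B+V'}(3,2)v=sU_B(3,2)y\in E.
\]
The potentials $sW$ and $V'$ act on disjoint time intervals, and $V=sW+V'$ proves the lemma.
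\end{proof}

\subsection{Uniform angle and uniform domination}

Let $B$, $F_0$ and $E_n$ be as in Theorem~\ref{thmC}, and assume that (i) fails. Put $A_j=U_B(j+1,j)$. Say that a vector is \emph{reachable at time $j$} if it equals $U_{B+V}(j,0)v_0$, for some $v_0\in F_0\setminus\{0\}$ and some potential $V$ on $[0,j]$ with $\|V\|_\infty\leq\eps/2$. The nonzero vectors of $F_j$ are reachable at time $j$. Since (i) fails, no vector reachable at time $j$ lies in $E_j$.

Let $\kappa$ be given by the Steering Lemma for $r$ and $\eps/2$. Let $\eta$ be given by the Jump Lemma for $\kappa$ and $\eps/2$. In both lemmas we use $L+1$ as the bound on the potentials. Below, $1\leq j\leq n-2$.

\smallskip\noindent\textbf{Step 1. Reachable vectors decay slowly.} \emph{If $v$ is reachable at time $j$, then $\|A_jv\|\geq\kappa\|v\|$.}

Suppose not. Let $V$ be the potential that produces $v$, extended by zero after time $j$. Apply the Steering Lemma to $B+V$ on $[j-1,j+2]$, with the subspace $E_{j+2}$. It gives a further perturbation, of norm at most $\eps/2$, that sends $v_0$ into $E_{j+2}$, and hence into $E_n$. The total perturbation has norm at most $\eps$, so (i) holds. This is a contradiction.

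\smallskip\noindent\textbf{Step 2. Uniform angle.} By Step 1, the Jump Lemma applies on $[j,j+1]$, an interval where no perturbation has been made yet. Therefore:
\begin{equation}\label{eq:reach}
\begin{gathered}
\text{if $v$ is reachable at time $j$ and $\|a\|\leq\eta\|v\|$,}\\
\text{then $A_j(v+a)$ is reachable at time $j+1$.}
\end{gathered}
\end{equation}
In particular $v+a\notin E_j$. So every $v$ reachable at time $j$ satisfies
\begin{equation}\label{eq:angle}
\dist(v,E_j)\geq\eta\|v\| .
\end{equation}
The space $F_j$ has dimension $r$, and $E_j$ has codimension at most $r$. It follows that $\HH=E_j\oplus F_j$, with $\|P_j\|\leq1/\eta$ and $\|I-P_j\|\leq2/\eta$.

\smallskip\noindent\textbf{Step 3. Uniform domination.} Let $\ell\geq1$ and $j+\ell\leq n-2$. Take unit vectors $v\in F_j$ and $e\in E_j$. Put
\[
v_i=U_B(j+i,j)v,\qquad e_i=U_B(j+i,j)e,\qquad \mu=\eta^2/2.
\]
We claim that, for $1\leq i\leq\ell$, the vector
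\[
x_i=v_i+\eta(1+\mu)^{i-1}e_i
\]
is reachable at time $j+i$. For $i=1$, this is \eqref{eq:reach} with $a=\eta e$. If $x_i$ is reachable and $i<\ell$, then $a=\mu(I-P_{j+i})x_i$ has norm at most $\eta\|x_i\|$, and $A_{j+i}(x_i+a)=x_{i+1}$. So \eqref{eq:reach} proves the claim.

By \eqref{eq:angle}, $\|v_\ell\|\geq\dist(x_\ell,E_{j+\ell})\geq\eta\|x_\ell\|$. Hence
\[
\eta(1+\mu)^{\ell-1}\|e_\ell\|=\|(I-P_{j+\ell})x_\ell\|\leq2\eta^{-1}\|x_\ell\|\leq2\eta^{-2}\|v_\ell\| .
\]
Together with Steps 1 and 2, this gives (ii), with $\lambda=(1+\mu)^{-1}$ and $C=\max(\kappa^{-1},4\eta^{-3})$. The proof of Theorem~\ref{thmC} is complete. \qed

\end{document}
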